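\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\cX}{\mathcal X^1(M)}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\dist}{\operatorname{dist}}

\title[Star flows with infinitely many classes]
{Star flows may have infinitely many chain recurrence classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the conjecture of Zhu, Gan and Wen that every star flow has
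finitely many chain recurrence classes. On every closed manifold of
dimension at least three there is a $C^\infty$ star flow with a
singular-hyperbolic attracting set in which infinitely many chain
recurrence classes are horseshoes. Such flows occur persistently in
one-parameter families.

We then prove a substitute for the conjecture, valid for every
multi-singular hyperbolic flow. Apart from finitely many, its classes form
finitely many totally ordered sequences, and only $O(\log T)$ classes
contain a periodic orbit of period at most $T$. Our examples show that this
bound is sharp.
\end{abstract}

\maketitle

\section{Introduction}

By Smale's spectral decomposition theorem \cite{Sm}, the recurrent part of a
uniformly hyperbolic system consists of finitely many transitive pieces. In
their work on the stability conjecture, Liao and Ma\~n\'e were led to an
apparently weaker condition, the \emph{star property}: all periodic orbits
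and singularities are hyperbolic, and this remains so after any small $C^1$
perturbation. For diffeomorphisms \cite{Ao,Ha} and for flows without
singularities \cite{GW}, the star property implies uniform hyperbolicity,
and so there are finitely many chain recurrence classes.

The geometric Lorenz attractors \cite{ABS,GuW} show that a star flow with
singularities need not be uniformly hyperbolic. They are
singular-hyperbolic, in the sense of Morales, Pacifico and Pujals
\cite{MPP}. This led Zhu, Gan and Wen \cite{ZGW}, see also \cite{SGW}, to
conjecture that \emph{the chain recurrent set of every star flow is
singular-hyperbolic and consists of finitely many chain recurrence classes}.

The first half of the conjecture has been corrected. Following da Luz's
example \cite{dL}, Bonatti and da Luz \cite{BdL} introduced multi-singular
hyperbolicity and proved that it holds on an open and dense set of star
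flows. The second half is known as the spectral decomposition conjecture,
and the results in its favor concern generic vector fields. Generic
finiteness in dimension three follows from \cite{MP}. In any dimension,
Pacifico, Yang and Yang \cite{PYY} proved that a generic star flow has
finitely many Lyapunov stable classes, and that its classes of positive
entropy are isolated. See \cite{RV} for recent work on generic
sectional-hyperbolic classes, and \cite{PYYZ} for expansiveness and the
growth of periodic orbits. It was also known that distinct homoclinic
classes of a singular-hyperbolic set may intersect \cite{BMP}, but
intersecting homoclinic classes lie in a single chain recurrence class.

Our first result is that the finiteness conjectured in \cite{ZGW} is false,
already for singular-hyperbolic flows in dimension three. The variant
restricted to generic vector fields is a different statement, which we do
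not address. Our second result describes how the classes of a multi-singular
hyperbolic flow are arranged when there are infinitely many.

The tool comes from Ara\'ujo, Pacifico, Pujals and Viana \cite{APPV}. They
choose cross-sections on which the Poincar\'e map preserves a contracting
foliation, and study a singular-hyperbolic attractor through the piecewise
expanding map induced on the leaves. The finiteness of the absolutely
continuous ergodic measures of that map is the source of their physical
measure. We apply the same reduction to an attracting set which is not
transitive, and look at the orbits that Lebesgue measure does not see. A
singularity with one escaping separatrix acts on these orbits like a flat
piece of the quotient map. The map can then be infinitely renormalizable in
spite of its expansion.

\subsection{Star flows and singular-hyperbolicity}

Let $M$ be a closed Riemannian manifold of dimension $d$, and $\cX$ the
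space of $C^1$ vector fields with the $C^1$ topology. The flow of $X$ is
written $X_t$. An $\varepsilon$-pseudo-orbit is a concatenation of orbit
segments of duration at least $1$, with jumps smaller than $\varepsilon$.
Two points are in the same \emph{chain recurrence class}, or simply
\emph{class}, if each is joined to the other by $\varepsilon$-pseudo-orbits
for all $\varepsilon>0$. The chain recurrent set is the union of the
classes.

We call a compact invariant set \emph{singular-hyperbolic} if its
singularities are hyperbolic and it has a dominated splitting
$E^s\oplus E^{cu}$, with $E^s$ uniformly contracted, $\dim E^{cu}=2$, and
area uniformly expanded along $E^{cu}$. We use the following standard facts.

\begin{itemize}
\item[(S1)] Any two points of a class are joined by
$\varepsilon$-pseudo-orbits inside the class. If $X^n\to X$, every Hausdorff
limit of classes of the $X^n$ lies in a class of $X$ \cite{Co}.
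\item[(S2)] A uniformly hyperbolic class is isolated in the chain recurrent
set. If it is not a singularity, it is a \emph{basic set}, and in particular
a homoclinic class. We call it \emph{non-trivial} if it is not a single
orbit.
\item[(S3)] Singular-hyperbolicity of an attracting set persists under $C^1$
perturbations. Its compact invariant subsets without singularities are
uniformly hyperbolic \cite{MPP}.
\item[(S4)] A continuous linear cocycle over a flow on a compact space is
uniformly contracting if its Lyapunov exponents are negative for every
ergodic measure \cite{SS}.
\end{itemize}

\subsection{Infinitely many classes}

\begin{maintheorem}\label{t.A}
Let $d\ge3$. There are a compact region $U\subset M$, an open set
$\cV\subset\cX$ of star vector fields, and open subsets $\cV^-,\cV^+$ joined
by a $C^\infty$ arc in $\cV$, with the following properties.
\begin{enumerate}
\item Every $Y\in\cV$ points inward along $\partial U$, and the attracting
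set $\Lambda_Y=\bigcap_{t\ge0}Y_t(U)$ is singular-hyperbolic. Outside
$\Lambda_Y$, the chain recurrent set consists of finitely many hyperbolic
singularities.
\item Every continuous arc in $\cV$ from $\cV^-$ to $\cV^+$ contains
uncountably many $Y$ for which infinitely many chain recurrence classes are
non-trivial basic sets.
\end{enumerate}
\end{maintheorem}

\begin{maincorollary}
Every closed manifold of dimension at least three carries a $C^\infty$ star
flow with infinitely many chain recurrence classes. A singular-hyperbolic
attracting set of a three-dimensional flow may contain infinitely many
pairwise disjoint non-trivial homoclinic classes.
\end{maincorollary}

\subsection{Towers}

At a regular point $x$ let $\cN_x=X(x)^\perp$. The \emph{linear Poincar\'e
flow} $\Psi_t$ is $DX_t$ followed by orthogonal projection to $\cN$. We use
the definition of Crovisier, da Luz, Yang and Zhang \cite{CLYZ}.

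\begin{definition}
A compact invariant set $K$ is \emph{multi-singular hyperbolic} if $\Psi_t$
has a dominated splitting $\cN^s\oplus\cN^u$ over its regular points and the
following hold.
\begin{itemize}
\item[(M1)] There are $\eta,T>0$ and a compact isolating neighborhood $V$ of
the singularities of $K$ such that $\|\Psi_t|\cN^s_x\|$ and
$\|\Psi_{-t}|\cN^u_{X_t(x)}\|$ are less than $e^{-\eta t}$ whenever $t>T$ and
$x,X_t(x)\in K\setminus V$.
\item[(M2)] At each singularity $\sigma\in K$ there is an invariant
splitting $E^{ss}\oplus E^c\oplus E^{uu}$, of dimensions $\dim\cN^s$, $1$,
$\dim\cN^u$, with
\[
0<|\lambda^c|<\min\{-\lambda^{ss},\lambda^{uu}\}.
\]
Here $\lambda^c$ is the eigenvalue of $DX(\sigma)$ on $E^c$, $\lambda^{ss}$
is the largest real part of an eigenvalue on $E^{ss}$, and $\lambda^{uu}$ is
the smallest one on $E^{uu}$.
\item[(M3)] At least one of $W^{ss}(\sigma)$ and $W^{uu}(\sigma)$ meets $K$
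only at $\sigma$.
\end{itemize}
A vector field is multi-singular hyperbolic if each of its classes is such a
set or a hyperbolic singularity.
\end{definition}

These vector fields form an open and dense subset of the star vector fields
\cite{BdL,CLYZ}. We need three facts from \cite[Theorems B and C]{CLYZ}. The
maximal invariant set in a small neighborhood of a multi-singular hyperbolic
set is multi-singular hyperbolic. A multi-singular hyperbolic set without
singularities is uniformly hyperbolic. A singular-hyperbolic class which is
not a singularity is multi-singular hyperbolic. By the last fact, the next
theorem applies to every $Y\in\cV$.

We write $A\to B$ if some orbit has its $\alpha$-limit set in $A$ and its
$\omega$-limit set in $B$. Let $N_X(T)$ be the number of classes containing
a periodic orbit of period at most $T$.

\begin{maintheorem}\label{t.B}
Let $X\in\cX$ be multi-singular hyperbolic. Apart from finitely many, the
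classes of $X$ can be arranged in finitely many infinite sequences of basic
sets, called \emph{towers}. For each tower $(\Lambda_n)_{n\ge1}$ there are a
singularity $\sigma$ and constants $C,\theta>1$ such that, either for $X$ or
for $-X$,
\begin{enumerate}
\item $\Lambda_n\to\Lambda_m$ for all $n<m$, and $\Lambda_n\to\sigma$ for all
$n$;
\item every periodic orbit in $\Lambda_n$ has period at least
$C^{-1}\theta^n$.
\end{enumerate}
In particular $N_X(T)=O(\log T)$.
\end{maintheorem}

A Lyapunov stable class contains every orbit whose $\alpha$-limit set lies
in it. So each tower has at most one such class, and the genericity
assumption in \cite{PYY} can be replaced by multi-singular hyperbolicity.

\begin{maincorollary}
Every multi-singular hyperbolic vector field has finitely many Lyapunov
stable chain recurrence classes.
\end{maincorollary}

The logarithmic bound is attained.

\begin{maintheorem}\label{t.C}
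The set $\cV$ of Theorem~\ref{t.A} contains a $C^\infty$ vector field $X$
such that $C^{-1}\log T\le N_X(T)\le C\log T$ for some $C>1$ and all large
$T$.
\end{maintheorem}

\subsection{Related constructions}

Horseshoes cut by the stable manifold of a singularity go back to
\cite{LP,BLMP}. The closest precedent for our examples is the study by
Homburg, Kokubu and Krupa \cite{HKK} of the destruction of a horseshoe by
homoclinic bifurcations, where a one-dimensional reduction and kneading
theory are also used. Our substitutions are cases of the $*$-product of
\cite{DGP}, and the resulting hierarchy of Cantor sets is that of an
infinitely renormalizable unimodal map \cite{JR}. For Theorem~\ref{t.B} we
examine a periodic orbit at its closest approach to a singularity. This idea
goes back to Liao, and is used in \cite{SGW,PYY} to connect periodic orbits
to singularities. We make it quantitative in order to connect periodic
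orbits to one another.

Section~\ref{s.model} constructs the flows and their quotient maps.
Theorem~\ref{t.A} and the lower bound in Theorem~\ref{t.C} are proved in
Section~\ref{s.proofA}. Section~\ref{s.manifolds} estimates the invariant
manifolds of periodic orbits near a singular class, and
Section~\ref{s.proofB} deduces Theorem~\ref{t.B}. The letter $C$ denotes
large constants whose value may change.

\section{Cross-sections and quotient maps}\label{s.model}

We first choose a family of interval maps. We then realize it by flows, in
the manner of the geometric Lorenz model, and check that the reduction to
one dimension survives $C^1$ perturbations.

\subsection{The interval maps}

Let $I=[-8,12]$ and $D=\{c_1,c_2,c_3\}$ with $c_1=-4$, $c_2=4$, $c_3=8$. Let
$I_0,\dots,I_3$ be the components of $I\setminus D$, from left to right. Fix
a $C^\infty$ family $f_\mu:I\setminus D\to I$, $\mu\in[0,4]$, such that
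\begin{itemize}
\item on each of $I_0$ and $I_3$, the map increases from $-7$ to $-1$;
\item on $I_1$ it increases from $-7$ to $10$, and $f_\mu(0)=0$;
\item on $I_2$ it decreases from $10$ to $\mu$, and only this branch depends
on $\mu$;
\item $|f_\mu'|\ge5/4$, and close to each $c_i$, on either side, $f_\mu(x)$
is a constant plus or minus $|x-c_i|^{1/2}$.
\end{itemize}
This is possible because all the prescribed average slopes are at least
$3/2$ in absolute value.

\subsection{The vector fields}

Choose a point $m_k$ in the interior of each $I_k$. Let $A:\R\to\R$ be a
smooth function whose zeros are the $c_i$ and the $m_k$, all simple, with
$A(x)=2(x-c_i)$ near $c_i$. On $\R\times\R^{d-2}\times\R$ consider
\begin{equation}\label{e.field}
\dot x=A(x),\qquad \dot y=-4y,\qquad \dot z=-z .
\end{equation}
The points $\sigma_i=(c_i,0,0)$ are saddles with eigenvalues $2,-1,-4$. Put
$B=[-1,1]^{d-2}$ and $\Sigma=I\times B\times\{1\}$.

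In the $(x,z)$-plane, $(m_k,0)$ is a sink. Take a small circle around it and
delete a short open arc around its lowest point. This leaves an arc $E_k$
transverse to the flow. The planar orbits of $I_k\times\{1\}$, and the
adjacent unstable separatrices, cross the interior of $E_k$. Let
$\varphi_k:I_k\to E_k$ be the transition map. An orbit starting at
$(c_i\pm\xi,1)$ reaches $|x-c_i|=\varepsilon$ at height
$(\xi/\varepsilon)^{1/2}$. So near $c_i$ the map $\varphi_k$ is a smooth
function of $|x-c_i|^{1/2}$ with non-zero derivative. Hence
$f_\mu\circ\varphi_k^{-1}$ extends to a smooth family of diffeomorphisms
\[
\psi_{k,\mu}:E_k\to[-15/2,\,11],
\]
which we take independent of $\mu$ near the ends of $E_k$.

Keep the field \eqref{e.field} near the closure of the orbit segments going
from $\Sigma$ to the sets $E_k\times B$. The circles being small, these
segments end in $E_k\times\frac12B$. Lead the flow from each $E_k\times B$
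back to $\Sigma$ through a flow box, with constant transit time and with
transition map
\[
(\xi,y)\longmapsto\big(\psi_{k,\mu}(\xi),L_k(y)\big)
\qquad\text{for } y\in\tfrac12B.
\]
Here the $L_k:B\to\operatorname{int}B$ are similarities of ratio $1/10$ with
disjoint images. Since $d\ge3$, the four boxes can be embedded disjointly,
as thickenings of four arcs, once the orientation of each $L_k$ is suitably
chosen. The dependence on $\mu$ can be confined to the interior of one box.
We call the resulting vector fields $X^\mu$. Their first return maps to
$\Sigma$ have the form
\begin{equation}\label{e.return}
(x,y)\longmapsto\big(f_\mu(x),H(x,y)\big),\qquad \|\partial_yH\|\le1/10 .
\end{equation}

Let $W$ be the union of the four boxes with the closure of the orbit
segments above. It is compact and forward invariant. An orbit starting near
$W$ stays near $W$, and either enters $W$ or converges to some $\sigma_i$.
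Thus $W$ is asymptotically stable. It therefore has a compact neighborhood
$U$, with smooth boundary along which the field points inward, whose maximal
invariant set lies in $W$. The same $U$ serves for all $\mu$, because the
fields agree outside $W$.

Place $U$ in a coordinate ball of $M$. On $M\setminus\operatorname{int}U$
take a Morse function for which $\partial U$ is a regular level and the set
of minima. Glue its negative gradient to $X^\mu$ by a convex combination in
an outer collar of $U$. Now $X^\mu$ is a $C^\infty$ family on $M$, and its
chain recurrent set outside $U$ is a finite set of hyperbolic singularities.

\begin{lemma}\label{l.sh}
The attracting set $\Lambda$ of $X^\mu$ in $U$ is singular-hyperbolic.
\end{lemma}

\begin{proof}
The $y$-directions, carried through the boxes by the flow, form a continuous
invariant bundle $E^s$ over $\Lambda$. Let $F=T_\Lambda M/E^s$. For the
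Dirac measure at $\sigma_i$, the Lyapunov exponents are $-4$ on $E^s$ and
$-1,2$ on $F$. For any other ergodic measure, typical orbits cross $\Sigma$
with positive frequency. By \eqref{e.return}, the exponents on $E^s$ are then
negative. On $F$ one exponent is zero and the other is positive, since
$|f_\mu'|\ge5/4$.

Apply (S4) to the cocycles induced on $E^s$, on $\operatorname{Hom}(F,E^s)$
and on the dual of $\bigwedge^2F$. The first is the required contraction.
The second shows that the graph transform is a contraction on the
complements of $E^s$, and its fixed point $E^{cu}$ dominates $E^s$. The third
gives the expansion of area on $E^{cu}$.
\end{proof}

\subsection{Stable foliations for nearby flows}

\begin{proposition}\label{p.quotient}
The arc $(X^\mu)$ has an open neighborhood $\cV$ of star vector fields
satisfying Theorem~\ref{t.A}(1). For each $Y\in\cV$ there are a
cross-section $\Sigma_Y$, a continuous projection $\pi:\Sigma_Y\to I$, a set
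$D=\{c_1,c_2,c_3\}$ and a map $f:I\setminus D\to I$ such that:
\begin{itemize}
\item[(a)] The first return map $R$ is defined on $\pi^{-1}(I\setminus D)$
and $\pi\circ R=f\circ\pi$. Its iterates contract the fibers of $\pi$
uniformly.
\item[(b)] The four branches of $f$ are continuous and strictly monotone.
Their limits at the points of $D$, called \emph{singular values}, are the
projections of the first intersections of the unstable separatrices with
$\Sigma_Y$. The set $D$ and the branches vary continuously with $Y$, and
$f=f_\mu$ for $Y=X^\mu$.
\item[(c)] If $f^n$ is defined on an interval $J$, then $|J|\le C\lambda^n$,
where $\lambda<1$.
\item[(d)] A backward half-orbit in $\Lambda_Y$ which does not meet
$\Sigma_Y$ converges to a singularity.
\end{itemize}
\end{proposition}

\begin{proof}
Theorem~\ref{t.A}(1) holds near the arc by Lemma~\ref{l.sh}, (S1) and (S3).
By (S3) it implies that all periodic orbits and singularities are
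hyperbolic, so these fields are star.

The stable bundle of a partially hyperbolic attracting set extends to a
continuous invariant bundle on the trapping region, tangent to an invariant
topological foliation by strong-stable manifolds \cite{AM17}; see also
\cite[Section 2]{AM19}. The local leaves are given by the stable manifold
theorem \cite{HPS} with uniform constants, so they depend continuously on
the point and on $Y$. As in \cite[Section 2]{APPV}, slide them along the
flow to the hyperplane $z=1$. For $X^\mu$ the resulting leaves are the sets
$\{x\}\times B$. For nearby $Y$ they are graphs over $B$ of small slope. Let
$\Sigma_Y$ be the union of the leaves through $I\times\{0\}$, and let $\pi$
send the leaf of $(x,0)$ to $x$.

The local stable manifold of the continuation of $\sigma_i$, extended up to
the section, cuts it along one leaf. This defines $c_i$. Orbits starting
close to this leaf, but not on it, pass near $\sigma_i$ and then follow a
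separatrix. The other orbits follow those of $X^\mu$ for a bounded time. In
both cases they return to $\Sigma_Y$, at a definite distance from its
boundary. So $R$ sends whole leaves into leaves, which gives (a). As $R$ is a
local homeomorphism preserving the foliation, $f$ is continuous and locally
injective. The description of the returns gives the rest of (b).

Along $I\times\{0\}$, the plane spanned by $\partial_x$ and $Y$ is uniformly
transverse to the stable bundle. By domination its iterates approach
$E^{cu}$, and their area grows exponentially. The norm of $Y$ and its angle
with the section are bounded away from zero on $\Sigma_Y$. Hence $R^n$
multiplies the length of $J\times\{0\}$ by at least $C^{-1}\lambda^{-n}$. For
large $n$ the image is a curve uniformly transverse to the $y$-directions,
so its length is bounded. This proves (c).

Finally, remove from $U$ a thin open flow box around the interior of
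$\Sigma$. For $X^\mu$, the maximal invariant set of the remainder is
$\{\sigma_1,\sigma_2,\sigma_3\}$. By compactness and hyperbolicity, for
nearby $Y$ it consists of their continuations. This gives (d).
\end{proof}

By (a), if $P\subset I\setminus D$ is compact and $f(P)\subset P$, the
maximal invariant set of $R$ over $P$ is conjugate to the natural extension
of $f|P$. We call its suspension the \emph{lift} of $P$. It is a compact
invariant subset of $\Lambda_Y$ without singularities. Periodic orbits lift
to periodic orbits, and transitive sets to transitive sets.

\section{Construction of infinitely many classes}\label{s.proofA}

There are three steps in the proof of Theorem~\ref{t.A}. We code the orbits
that use only the two middle branches of $f$. We show that every arc across
$\cV$ contains a field for which one separatrix has a prescribed, infinitely
renormalizable itinerary. For that field we exhibit an increasing sequence
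of repellers inside $\Lambda_Y$.

\subsection{Itineraries}

Let $Y\in\cV$. We keep the names $I_0,\dots,I_3$ for the domains of the
branches, and write $c=c_3$ and $v=f(c^-)$. It is convenient to set $f(c)=v$.
The branch on $I_1$ has a fixed point $p$. It is unique by
Proposition~\ref{p.quotient}(c), and so it varies continuously with $Y$.
Shrinking $\cV$, we have $v<c$ and
\begin{equation}\label{e.position}
\sup f(I_0\cup I_3)<p,\qquad f(c_1^+)<p,\qquad f(c_2^\pm)>c .
\end{equation}

Define $g_0,g_1:[p,c]\to[p,c]$ as follows. The point $g_0(y)$ is the preimage
of $y$ in $[p,c_2)$, and $g_1(y)$ is the preimage of $\max\{y,v\}$ in
$(c_2,c]$. Thus $g_0$ is increasing and $g_1$ is non-increasing. Their images
$J_0$ and $J_1$ are compact intervals on the two sides of $c_2$.

Let $\Omega=\{0,1\}^{\mathbb N}$, with shift $S$. For $\omega\in\Omega$, the
set $g_{\omega_0}\cdots g_{\omega_{n-1}}([p,c])$ is a point, or an interval on
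whose interior $f^n$ is defined. By Proposition~\ref{p.quotient}(c), these
nested sets shrink to a point $h(\omega)=h_Y(\omega)$, which depends
continuously on $(Y,\omega)$. Clearly $h(\omega)=g_{\omega_0}(h(S\omega))$.

We give $\Omega$ the unimodal order. Suppose $\omega$ and $\omega'$ first
differ at place $n$. Then $\omega\prec\omega'$ means $\omega_n<\omega'_n$ if
the number of earlier ones is even, and $\omega_n>\omega_n'$ if it is odd.
The smallest sequence is $0^\infty$, and $h$ is non-decreasing. Put
\[
\Omega_\kappa=\{\omega: S^j\omega\preceq\kappa\text{ for all }j\ge0\}.
\]

\begin{lemma}\label{l.coding}
Suppose that $\kappa$ begins with $1$ and $h(S\kappa)=v$. Then $h(\kappa)=c$.
On $\Omega_\kappa$ the map $h$ is strictly increasing, and
$f\circ h=h\circ S$.
\end{lemma}

\begin{proof}
We have $h(\kappa)=g_1(v)=c$. Let $\omega\in\Omega_\kappa$. If $\omega_0=1$,
then $S\omega\succeq S\kappa$, so $h(S\omega)\ge v$ and
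$f(h(\omega))=h(S\omega)$. If $\omega_0=0$, this identity is immediate.
Therefore $f^j(h(\omega))\in J_{\omega_j}$ for all $j$, and $h$ is injective
on $\Omega_\kappa$.
\end{proof}

\subsection{Infinitely renormalizable sequences}

For $k\in\{3,4\}$ let $\zeta_k$ be the substitution
\[
\zeta_k(0)=1\,0^{k-2}\,1,\qquad \zeta_k(1)=1\,0^{k-2}\,0 .
\]
Given $(k_n)_{n\ge1}$ with $k_n\in\{3,4\}$, put
$Z_n=\zeta_{k_1}\circ\dots\circ\zeta_{k_n}$ and $\ell_n=k_1\cdots k_n$. Then
$S^{\ell_n}\circ Z_n=Z_n\circ S$.

\begin{lemma}\label{l.subst}
The words $Z_n(0)$ and $Z_n(1)$ differ exactly in their last symbol. The map
$Z_n:\Omega\to\Omega$ is strictly increasing. If $\ell_n\nmid j$, then
\begin{equation}\label{e.shift}
S^jZ_n(\omega)\prec Z_n(\omega')\qquad\text{for all }\omega,\omega'\in\Omega .
\end{equation}
\end{lemma}

\begin{proof}
Consider first a single $\zeta_k$. The first assertion is clear. The number
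of ones in $\zeta_k(i)$ has the parity of $i$, and $\zeta_k(0)\prec\zeta_k(1)$.
So $\zeta_k$ is strictly increasing. If $k\nmid j$, then $S^j\zeta_k(\omega)$
begins with $0$ or $11$, whereas $\zeta_k(\omega')$ begins with $10$. This
gives \eqref{e.shift}.

Now use $Z_n=Z_{n-1}\circ\zeta_{k_n}$. The first two assertions follow by
induction, and so does \eqref{e.shift} if $\ell_{n-1}\nmid j$. Otherwise
$j=\ell_{n-1}j'$ with $k_n\nmid j'$, and we apply $Z_{n-1}$ to
$S^{j'}\zeta_{k_n}(\omega)\prec\zeta_{k_n}(\omega')$.
\end{proof}

Each word $Z_n(1)$ is a prefix of the next, so these words converge to a
sequence $\kappa$. For every $n$ we have $\kappa=Z_n(\kappa^{(n)})$, where
$\kappa^{(n)}$ is the sequence associated with $(k_{n+1},k_{n+2},\dots)$.
Since $\kappa$ begins with $1\,0^{k_1-1}1$, it determines $k_1$ and
$\kappa^{(1)}$, and hence all the $k_n$. So the sequences $\kappa$ obtained in
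this way form a Cantor set $\cK$. They all begin with $100$. Taking
$\ell_n>j$ in \eqref{e.shift}, we see that $\kappa\in\Omega_\kappa$.

Let $\alpha_n=Z_n(0^\infty)$. By Lemma~\ref{l.subst}, this sequence has
period $\ell_n$, it is the largest of its shifts, and
\[
\alpha_1\prec\alpha_2\prec\dots\prec\kappa .
\]
Let $G\subset\Omega$ be the set of sequences without two consecutive zeros.
The set $G_n=\bigcup_jS^jZ_n(G)$ is an infinite transitive subshift. Every
element of $G$ is larger than $0^\infty$. It is also smaller than every
sequence beginning with $100$, such as
$\zeta_{k_{n+1}}\zeta_{k_{n+2}}(0^\infty)$. With Lemma~\ref{l.subst} this
gives
\begin{equation}\label{e.Gn}
\alpha_n\prec\max G_n\prec\alpha_{n+2}.
\end{equation}
In particular $\alpha_n\in\Omega_\kappa$ and $G_n\subset\Omega_\kappa$.

\subsection{Choice of the parameter}\label{s.parameter}

Define the continuous function
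\[
\Delta(Y,\kappa)=v(Y)-h_Y(S\kappa)\qquad\text{on }\cV\times\cK.
\]
Let $\cV^\pm$ be the set of $Y$ such that $\pm\Delta(Y,\kappa)>0$ for all
$\kappa\in\cK$. Both sets are open. The sequence $S\kappa$ begins with $0$ and
contains a $1$, so $p<h(S\kappa)<c_2$. Since $v=p$ for $X^0$ and $v=c_2$ for
$X^4$, we have $X^0\in\cV^-$ and $X^4\in\cV^+$.

Take any continuous arc in $\cV$ from $\cV^-$ to $\cV^+$. For each
$\kappa\in\cK$ it contains some $Y$ with $\Delta(Y,\kappa)=0$. Different
sequences give different fields. Indeed, if $\kappa\prec\kappa'$ corresponded
to the same $Y$, both would lie in $\Omega_{\kappa'}$ and have image $c$,
contrary to Lemma~\ref{l.coding}.

Until the end of Section~\ref{s.proofA} we fix $\kappa\in\cK$ and $Y\in\cV$
with $\Delta(Y,\kappa)=0$.

\subsection{A sequence of repellers}

Put $q_n=h(\alpha_n)$, so that $p<q_1<q_2<\dots<c$. Let
\[
P_n=\{x: f^j(x)\text{ is defined and lies in }[p,q_n]\text{ for all }j\ge0\}.
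\]
Points between $J_0$ and $J_1$, other than $c_2$, are mapped beyond $c$. So
$P_n$ is a compact subset of $(J_0\cup J_1)\setminus\{c\}$.

\begin{lemma}\label{l.trap}
Write $q=q_n$, $\ell=\ell_n$ and $H_j=f^j([q,c])$.
\begin{enumerate}
\item For $0\le j\le\ell-1$, the map $f^j$ is a homeomorphism from $[q,c]$ to
the interval $H_j$ with endpoints $h(S^j\alpha_n)$ and $h(S^j\kappa)$. This
interval lies in $J_0$ or $J_1$ for $j\le\ell-2$, and $H_{\ell-1}$ has one
endpoint in each.
\item $f^{-1}(P_n)\subset P_n$, and $P_n$ contains no singular value.
\item For some $\varepsilon>0$, every infinite forward orbit of $f$ contained
in $[p-\varepsilon,q+\varepsilon]$ is contained in $P_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sequences $\alpha_n$ and $\kappa$ begin with $Z_n(0)$ and $Z_n(1)$. They
agree in the first $\ell-1$ places and differ in the next. Item (1) follows
by induction from Lemma~\ref{l.coding}, because $f$ is strictly monotone on
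$J_0$ and on $J_1$.

The endpoints of $H_{\ell-1}$ are mapped by $f$ to $q$ and to
$h(Z_n(S\kappa^{(n)}))>q$. On $H_{\ell-1}$ the map $f$ increases to the left
of $c_2$ and decreases to the right. Hence
\begin{equation}\label{e.trap}
x\in(q,c]\quad\Longrightarrow\quad f^{\ell-1}(x)=c_2\ \text{ or }\ f^\ell(x)>q.
\end{equation}
So no point of $(q,c]$ is mapped into $P_n$, and in particular $v\notin P_n$.
By \eqref{e.position}, points outside $[p,c]$ are mapped to the left of $p$,
and the other singular values lie outside $[p,c]$. This proves (2).

Choose $\varepsilon$ with $c_1<p-\varepsilon$ and $q+\varepsilon<c$, and such
that $f^\ell$ is defined on $[q,q+\varepsilon]$. Consider an orbit in
$[p-\varepsilon,q+\varepsilon]$. If it has a point $x<p$, all later points lie
in $[p-\varepsilon,p)$, so every iterate of $f$ is defined on $[x,p]$. If it
has a point $x>q$, then $f^{j\ell}(x)\in(q,q+\varepsilon]$ for all $j$ by
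\eqref{e.trap}, so every iterate is defined on $[q,x]$. Both conclusions
contradict Proposition~\ref{p.quotient}(c).
\end{proof}

\begin{proposition}\label{p.repeller}
The lift $K_n$ of $P_n$ contains every class of $Y$ that it meets.
\end{proposition}

\begin{proof}
Let $V$ be a small compact neighborhood of $K_n$. We claim that a point
$z\in\Lambda_Y$ whose forward orbit stays in $V$ belongs to $K_n$. That
forward orbit crosses $\Sigma_Y$ infinitely often, and by
Lemma~\ref{l.trap}(3) it does so over $P_n$. By Lemma~\ref{l.trap}(2), all
earlier crossings are over $P_n$ too. There is no first crossing: by
Proposition~\ref{p.quotient}(d) it would lie over a singular value. The
claim follows.

Let $\Gamma$ be a class meeting $K_n$. Then $\Gamma\subset\Lambda_Y$. Suppose
$\Gamma\not\subset K_n$. By the claim, $\Gamma$ has a point outside $V$. Join
it to a point of $\Gamma\cap K_n$ by $\varepsilon$-pseudo-orbits inside
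$\Gamma$, and continue them by the true orbit of the final point. As
$\varepsilon\to0$, the points where they enter $V$ for the last time
accumulate on some $z\in\Gamma\cap\partial V$ whose forward orbit stays in
$V$. This contradicts the claim.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{t.A}}

By \eqref{e.Gn} and Lemma~\ref{l.coding}, the set $h(G_n)$ is infinite and
transitive, and it is contained in $P_{n+2}$ but not in $P_n$. Its lift lies
in a single class $\Gamma_n$. Proposition~\ref{p.repeller} gives
\[
\Gamma_n\subset K_{n+2}\qquad\text{and}\qquad\Gamma_n\cap K_n=\emptyset .
\]
The sets $K_n$ increase, so $\Gamma_2,\Gamma_4,\Gamma_6,\dots$ are distinct.
They contain no singularities, so they are basic sets by (S3) and (S2). They
are non-trivial because $h(G_n)$ is infinite. Together with
Proposition~\ref{p.quotient} and Section~\ref{s.parameter}, this proves
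Theorem~\ref{t.A}.\qed

\subsection{Growth of the periods}\label{s.periods}

We now take $k_n=3$ for all $n$, and $Y=X^\mu$ on the original arc. Let
$\gamma_n$ be the periodic orbit lifting that of $q_n$. Since
$q_n\in P_n\setminus P_{n-1}$, the $\gamma_n$ lie in distinct classes. The
lower bound in Theorem~\ref{t.C} is therefore a consequence of the next
lemma.

\begin{lemma}
The period of $\gamma_n$ is at most $C\cdot81^n$.
\end{lemma}

\begin{proof}
Put $L_n=\log(|I|/(c-q_n))$. For fixed $n$ put $u_j=\log(|I|/|H_j|)\ge0$, so
that $u_0=L_n$. The last interval $H_{3^n-1}$ contains the gap between $J_0$
and $J_1$, so $u_{3^n-1}\le C$.

On $J_0\cup J_1$ we have $|f'(x)|\le C(c-x)^{-1/2}$. Thus
$|H_{j+1}|\le C|H_j|^{1/2}$, that is,
\[
u_{j+1}\ge u_j/2-C .
\]
We use this for the indices $j$ divisible by $3^{n-1}$, of which there are at
most three. Any other index is divisible by $3^{i-1}$ but not by $3^i$, for
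some $1\le i<n$. There are at most $2\cdot3^{n-i}$ such indices. Both
$\alpha_n$ and $\kappa$ lie in $Z_i(\Omega)$, so \eqref{e.shift} gives
$H_j\subset[p,q_i]$ for them. Hence
\[
u_{j+1}\ge u_j-L_i/2-C .
\]
Combining these inequalities, we obtain
\[
\tfrac18L_n\le C\,3^n+\sum_{i=1}^{n-1}3^{n-i}L_i .
\]
The numbers $M_n=3^{-n}L_n$ thus satisfy $M_n\le C+8\sum_{i<n}M_i$. So
$M_n\le C9^n$ and $L_n\le C27^n$.

The orbit $\gamma_n$ crosses $\Sigma$ exactly $3^n$ times, over points
$x\le q_n$ of $J_0\cup J_1$. The return time over such a point is at most
$C+\frac12|\log(c-x)|\le C+L_n$. The lemma follows.
\end{proof}

\section{Invariant manifolds near a singular class}\label{s.manifolds}

From now on $X$ is any multi-singular hyperbolic vector field. Let $\Gamma$
be a class which contains a singularity and is not reduced to it. Let $K$ be
the maximal invariant set in a small compact neighborhood of $\Gamma$. It is
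multi-singular hyperbolic and has the same singularities as $\Gamma$.

Let $\cS^+$ be the set of those singularities with $\lambda^c<0$, and $\cS^-$
the set of those with $\lambda^c>0$. Reversing time exchanges the two sets.
For $\sigma\in\cS^+$, the manifold $W^{uu}(\sigma)=W^u(\sigma)$ contains a
regular point of $\Gamma$. So (M3) gives $W^{ss}(\sigma)\cap K=\{\sigma\}$.
For a periodic orbit $\gamma\subset K$ put
\[
a(\gamma)=\min\{1,\dist(\gamma,\cS^+)\},\qquad
b(\gamma)=\min\{1,\dist(\gamma,\cS^-)\}.
\]
We show that the unstable manifold of $\gamma$ has size at least of the order
of $a(\gamma)^2$, while $\gamma$ passes much closer than this to the stable
manifold of a singularity.

\subsection{Hyperbolicity with weights}

Let $\chi$ be a smooth function equal to $\pm1$ near $\cS^\pm$, and put
$w=|X|^\chi$ at regular points. The following is an explicit form of the
reparametrized hyperbolicity of \cite{BdL}.

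\begin{lemma}\label{l.weights}
There is $T>0$ such that, for every regular $x\in K$ and $x'=X_T(x)$,
\[
\|\Psi_T|\cN^s_x\|\le\frac{w(x')}{4w(x)},\qquad
\|\Psi_{-T}|\cN^u_{x'}\|\le\frac{w(x')}{4w(x)},\qquad
\|\Psi_T|\cN^s_x\|\,\|\Psi_{-T}|\cN^u_{x'}\|\le\frac14 .
\]
\end{lemma}

\begin{proof}
Let $\hat K$ be the closure, in the unit tangent bundle, of the set of
vectors $X(x)/|X(x)|$ with $x\in K$ regular. The flow $\Psi_t$ and its
dominated splitting extend continuously to $\hat K$, the fiber over $e$ being
$TM/\R e$. Since $W^{ss}(\sigma)\cap K=\{\sigma\}$, the part of $\hat K$ over
$\sigma\in\cS^+$ lies in $E^c\oplus E^{uu}$. For these two facts see
\cite{LGW,CLYZ}. By uniqueness of dominated splittings, over such a vector
$e$ the space $\cN^s$ is the image of $E^{ss}$, and
$\cN^u=(E^c\oplus E^{uu})/\R e$.

The cocycle $\rho_t(x)=w(X_t(x))/w(x)$ also extends continuously. Over
$\cS^\pm$ it equals $|DX_te|^{\pm1}$. By (S4), it suffices to check that
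$\rho_t^{-1}\Psi_t|\cN^s$ has negative exponents and $\rho_t\Psi_t|\cN^u$ has
positive exponents, for each ergodic measure on $\hat K$.

Suppose the measure lies over regular points. Typical orbits return
infinitely often to a compact set outside the neighborhood $V$ of (M1). At
those times $\rho_t^{\pm1}$ is bounded, and (M1) gives both signs. Suppose the
measure lies over $\sigma\in\cS^+$. The exponents of the first cocycle are at
most $\lambda^{ss}-\lambda^c<0$. The second cocycle measures the growth of
area of planes in $E^c\oplus E^{uu}$, so its exponents are at least
$\lambda^c+\lambda^{uu}>0$. The case of $\cS^-$ follows by reversing time. The
third inequality is domination.
\end{proof}

The extension to $\hat K$ also shows that the angle between $\cN^s$ and
$\cN^u$ is bounded away from zero. Another consequence is that
\begin{equation}\label{e.tangent}
T_yW^s(\sigma)=\cN^s_y\oplus\R X(y)
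\qquad\text{for }\sigma\in\cS^+\text{ and regular }y\in K\cap W^s(\sigma).
\end{equation}
Indeed, if $\xi\in\cN_y$ is tangent to $W^s(\sigma)$, then
$w(X_t(y))\,|\Psi_t\xi|\to0$. By Lemma~\ref{l.weights}, $\xi$ has no component
along $\cN^u$. The two sides of \eqref{e.tangent} have the same dimension by
(M2).

\subsection{The size of the invariant manifolds}

We identify a small ball in $\cN_x$ with its exponential image, which is a
cross-section at $x$. We use Liao's estimates in the following form, see
\cite[Section 2.2]{GY} and \cite{WW}. Given $T,\varepsilon>0$, there is
$\delta_0>0$ such that, for every regular $x$, the Poincar\'e map $R_x$ to
$\cN_{X_T(x)}$ is defined on the ball of radius $\delta_0|X(x)|$ in $\cN_x$.
On this ball $\|DR_x-\Psi_T\|\le\varepsilon$. The transition time differs from
$T$ by at most $\varepsilon T$, and the orbits stay within $\varepsilon|X|$ of
the orbit of $x$.

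\begin{lemma}\label{l.size}
For each small $\varepsilon$ there is $\delta>0$ with the following property.
Let $\gamma\subset K$ be a periodic orbit and $x\in\gamma$. Then $W^u(\gamma)$
contains the graph $W^u_x$ of a $\frac12$-Lipschitz map, vanishing at $0$,
from the ball of radius $\delta\,a(\gamma)^2/w(x)$ in $\cN^u_x$ to $\cN^s_x$.
Likewise $W^s(\gamma)$ contains such a graph $W^s_x$ over the ball of radius
$\delta\,b(\gamma)^2w(x)$ in $\cN^s_x$. The successive images of $W^s_x$ remain
in the balls on which Liao's estimates hold.
\end{lemma}

\begin{proof}
Extend $R_x-\Psi_T$ to an $\varepsilon$-Lipschitz map on all of $\cN_x$, by
composing it with the radial retraction to the ball. Put
$m_x=\|\Psi_{-T}|\cN^u_{X_T(x)}\|^{-1}$, which is bounded away from zero.

Suppose two points of $\cN_x$ differ by a vector $\xi=\xi^s+\xi^u$ with
$|\xi^s|\le\frac12|\xi^u|$, and let $\tilde\xi$ be the difference of their
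images. For small $\varepsilon$, both components of $\tilde\xi-\Psi_T\xi$ have
norm at most $\frac14m_x|\xi^u|$. Lemma~\ref{l.weights} then gives
\begin{equation}\label{e.cone}
|\tilde\xi^s|\le\tfrac38m_x|\xi^u|\le\tfrac12|\tilde\xi^u|,
\qquad w(X_T(x))\,|\tilde\xi^u|\ge3\,w(x)\,|\xi^u| .
\end{equation}
So the extended maps send $\frac12$-Lipschitz graphs over $\cN^u$ through the
origin to graphs of the same kind. Put $x_k=X_{-kT}(x)$. Push $\cN^u_{x_k}$
forward, let $k\to\infty$, and take a diagonal limit. We obtain an invariant
sequence of such graphs at the points $x_k$.

Let $\xi$ be on the graph at $x$, with $w(x)|\xi^u|\le\delta a(\gamma)^2$. By
\eqref{e.cone}, its preimages $\xi_k$ satisfy
$w(x_k)|\xi_k^u|\le3^{-k}\delta a(\gamma)^2$. The function $w|X|$ equals
$|X|^2$ near $\cS^+$, and it is bounded away from zero on the rest of $K$. So
$w|X|\ge C^{-1}a(\gamma)^2$ on $\gamma$. For small $\delta$ we conclude that
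$|\xi_k|\le3^{-k}\delta_0|X(x_k)|$. Thus the $\xi_k$ lie on a true orbit, which
converges to $\gamma$ in the past. Reversing time, which replaces $w$ by
$1/w$, gives the assertions on $W^s_x$.
\end{proof}

\subsection{The closest passage}

By (M2) we may fix $\eta>0$ and $\beta>1$ such that
\[
(1-\eta)(\lambda^{uu}-\eta)\ge\beta\,(|\lambda^c|+\eta)
\qquad\text{at every }\sigma\in\cS^+.
\]
We use Lemma~\ref{l.size} with a small $\varepsilon<\eta$. Around each
$\sigma\in\cS^+$ take a small closed isolating ball $Q$, and let $2Q$ be the
ball of twice the radius. If $Q$ is small enough, then
\begin{align}
|X(X_t(x))|&\ge C^{-1}e^{-(|\lambda^c|+\eta)t}\,|X(x)|
&&\text{along segments in }K\cap Q,\label{e.slow}\\
\dist(X_t(z),W^s_{loc}(\sigma))&\ge
C^{-1}e^{(\lambda^{uu}-\eta)t}\dist(z,W^s_{loc}(\sigma))
&&\text{along segments in }2Q.\label{e.fast}
\end{align}
The first inequality holds because the flow direction on $K\cap Q$ is close
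to $E^c\oplus E^{uu}$. The second is the usual expansion transverse to the
stable manifold.

Suppose $a(\gamma)$ is small. Choose $\sigma\in\cS^+$ and a point of $\gamma$
at distance $a(\gamma)$ from $\sigma$. Follow $\gamma$ backward from this
point until it first meets $\partial Q$. We call the point so reached the
\emph{entry point} $x(\gamma)$.

\begin{lemma}\label{l.passage}
Every point of $W^s_{x(\gamma)}$, and in particular $x(\gamma)$, is within
$Ca(\gamma)^{1+\beta}$ of $W^s_{loc}(\sigma)$.
\end{lemma}

\begin{proof}
Write $a=a(\gamma)$, and let $t$ be the time from the entry point to the
chosen closest point. By \eqref{e.slow}, $e^{-(|\lambda^c|+\eta)t}\le Ca$. Let
$z\in W^s_{x(\gamma)}$. By the last assertion of Lemma~\ref{l.size}, the orbit
of $z$ comes within $Ca$ of $\sigma$ at a time $t'\ge(1-\eta)t-C$, without
having left $2Q$. By \eqref{e.fast},
\[
\dist(z,W^s_{loc}(\sigma))\le Ca\,e^{-(1-\eta)(\lambda^{uu}-\eta)t}
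\le Ca^{1+\beta}.\qedhere
\]
\end{proof}

\section{Decomposition into towers}\label{s.proofB}

We keep the setting of Section~\ref{s.manifolds}. The inequality
$1+\beta>2$ will produce heteroclinic orbits, first from periodic orbits to
singularities and then between periodic orbits.

\subsection{Connections on the incoming cross-sections}

For $\sigma\in\cS^+$ let $F_\sigma$ be the compact set of points of
$K\cap\partial Q$ whose forward orbit stays in $Q$. Entry points approach the
union of these sets as $a(\gamma)\to0$.

By \eqref{e.tangent}, on the cross-section at $y\in F_\sigma$ there are $C^1$
coordinates $(s,u)\in\cN^s_y\times\cN^u_y$, tangent to the identity at $y$, in
which the trace of $W^s_{loc}(\sigma)$ is $\{u=0\}$. Suppose that $x(\gamma)$
is close to $y$. Project it along the flow to a point $(s_\gamma,u_\gamma)$ of
this section, and project its two graphs as well. Near $y$ the derivative of
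this projection is close to the identity, and the splitting is continuous.
Lemmas~\ref{l.size} and~\ref{l.passage} therefore give a constant
$\delta_1>0$ such that
\begin{itemize}
\item $W^u(\gamma)$ contains a $\frac23$-Lipschitz graph $s=\phi_\gamma(u)$
over $|u-u_\gamma|\le\delta_1a(\gamma)^2$;
\item $W^s(\gamma)$ contains a $\frac23$-Lipschitz graph $u=\psi_\gamma(s)$
over $|s-s_\gamma|\le\delta_1b(\gamma)^2$;
\item both graphs pass through $(s_\gamma,u_\gamma)$, and
$|\psi_\gamma|\le Ca(\gamma)^{1+\beta}$.
\end{itemize}
By compactness of $F_\sigma$, the constants and the required closeness do not
depend on $y$.

\begin{lemma}\label{l.tosigma}
There is $r_0>0$ such that $a(\gamma)<r_0$ implies $\gamma\to\sigma$, where
$\sigma\in\cS^+$ is the singularity chosen for $\gamma$. Moreover, if
$a(\gamma)<r_0$ and $b(\gamma)<r_0$, then $\gamma\subset\Gamma$.
\end{lemma}

\begin{proof}
For small $a(\gamma)$ we have
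$|u_\gamma|\le Ca(\gamma)^{1+\beta}<\delta_1a(\gamma)^2$. So the graph of
$\phi_\gamma$ meets $\{u=0\}$, and $\gamma\to\sigma$. By reversing time,
$\sigma'\to\gamma$ for some $\sigma'\in\cS^-$ when $b(\gamma)$ is small. Both
singularities lie in $\Gamma$, which gives the last assertion.
\end{proof}

Fix $\theta$ with $1<\theta<(1+\beta)/2$.

\begin{proposition}\label{p.connect}
There is $r_1\in(0,r_0)$ such that the periodic orbits in $K$ with
$a(\gamma)<r_1$ and $b(\gamma)\ge r_0$ split into finitely many families, each
associated with one singularity, with the following property. If $\gamma$
and $\gamma'$ are in the same family and $a(\gamma')^\theta\le a(\gamma)$, then
$\gamma\to\gamma'$.
\end{proposition}

\begin{proof}
Cover the sets $F_\sigma$ by finitely many open balls centered on them, of
radius much smaller than $\delta_1r_0^2$. If $r_1$ is small, every entry point
under consideration lies in one of these balls. We define the families by
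assigning each orbit to such a ball.

Let $\gamma,\gamma'$ be as in the statement, and use the coordinates at the
center of their ball. Put $a=a(\gamma)$, and let $B_\gamma$ be the domain of
$\phi_\gamma$. For $u\in B_\gamma$,
\[
|\phi_\gamma(u)-s_{\gamma'}|\le\delta_1a^2+|s_\gamma-s_{\gamma'}|
\le\delta_1r_0^2,
\]
so $\psi_{\gamma'}\circ\phi_\gamma$ is defined on $B_\gamma$. Since
$(1+\beta)/\theta>2$, for small $r_1$ we also have
\[
|\psi_{\gamma'}(\phi_\gamma(u))-u_\gamma|
\le Ca^{(1+\beta)/\theta}+Ca^{1+\beta}\le\delta_1a^2 .
\]
Thus $\psi_{\gamma'}\circ\phi_\gamma$ is a contraction of $B_\gamma$ into
itself. Its fixed point gives a point of $W^u(\gamma)\cap W^s(\gamma')$.
\end{proof}

\subsection{Conclusion of the proofs of Theorems~\ref{t.B} and~\ref{t.C}}

The field $X$ has finitely many singularities, since they are hyperbolic. By
(S2), a class which is not isolated in the chain recurrent set is one of the
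finitely many classes $\Gamma$ considered in Section~\ref{s.manifolds}. By
(S1), all but finitely many classes lie in the corresponding sets $K$. So it
suffices to treat the classes without singularities contained in one such
$K$. These are basic sets. In each of them choose a periodic orbit $\gamma$
of least period. We take $r_1$ small enough for Proposition~\ref{p.connect}
to hold for both $X$ and $-X$.

The chosen orbits with $a(\gamma)\ge r_1$ and $b(\gamma)\ge r_1$ lie in a
compact set of regular points. By Lemma~\ref{l.size}, their stable and
unstable graphs have uniform size. Two of them that pass close to each other
are therefore connected in both directions, and lie in the same class. By
compactness, there are finitely many such chosen orbits.

For each remaining one, $a(\gamma)<r_1$ or $b(\gamma)<r_1$. Up to reversing
time we consider the first case. Since $\gamma\not\subset\Gamma$,
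Lemma~\ref{l.tosigma} gives $b(\gamma)\ge r_0$. So $\gamma$ belongs to one of
the families of Proposition~\ref{p.connect}.

Let $\gamma\ne\gamma'$ be chosen orbits in one family, with
$a(\gamma')\le a(\gamma)$. The proposition gives $\gamma\to\gamma'$. The two
orbits lie in different classes, so $\gamma'\to\gamma$ is false. Applying the
proposition again, we get
\[
a(\gamma')<a(\gamma)^\theta .
\]
If the family contains finitely many chosen orbits, we count their classes
among the exceptions. Otherwise we can list them as $\gamma_1,\gamma_2,\dots$
with $a(\gamma_{n+1})<a(\gamma_n)^\theta$. Their classes $\Lambda_n$ satisfy
item (1) of Theorem~\ref{t.B}, by the above and Lemma~\ref{l.tosigma}.
Moreover
\[
\log\frac1{a(\gamma_n)}\ge\theta^{n-1}\log\frac1{r_1}.
\]
The orbit $\gamma_n$ travels from $\partial Q$ to distance $a(\gamma_n)$ from
$\sigma$, and $\log|X|$ has bounded derivative along orbits. As $r_1$ is small,
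the period of $\gamma_n$ is at least $C^{-1}\log(1/a(\gamma_n))$. Since this is
the least period in $\Lambda_n$, item (2) follows. This proves
Theorem~\ref{t.B}.

The vector field of Section~\ref{s.periods} is multi-singular hyperbolic.
Theorem~\ref{t.B} gives the upper bound on $N_X(T)$ for it, and the lower
bound was proved there. This proves Theorem~\ref{t.C}.\qed

\end{document}
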